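\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Im}{\operatorname{Im}}

\title{A sharp nonlinear stability theory for periodic waves\\ of the ``good'' Boussinesq equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

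\begin{document}
\maketitle

\begin{abstract}
Instability index theory proves that a periodic traveling wave is nonlinearly stable only when the wave is a constrained minimizer of the energy. This fails as soon as the perturbations have a longer period than the wave, or are localized on the line. We determine the stability under localized perturbations of every periodic traveling wave of the classical ``good'' Boussinesq equation. Each profile has an explicit critical speed. A faster wave is nonlinearly stable for all time in the energy space, up to a modulation of its phase. The same estimate holds for subharmonic perturbations, with constants independent of their period. At and below the critical speed there are arbitrarily small, smooth, localized perturbations for which the solution blows up in finite time. In the long-wave limit the critical speed reduces to the known threshold for solitary waves.
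\end{abstract}

\tableofcontents

\section{Introduction}

A wave train on a string or in a channel is rarely disturbed by a perturbation having exactly its own period. Realistic disturbances are localized, or are periodic on a much longer scale. Most of the nonlinear stability theory for periodic waves of Hamiltonian equations nevertheless concerns perturbations of the same period. In this paper we remove that restriction for the classical ``good'' Boussinesq equation
\[
\partial_t^2u+\partial_x^2(\partial_x^2u-u+u^2)=0,
\]
which we write as the system
\begin{equation}\label{gB}
\partial_tu=\partial_xv,\qquad \partial_tv=\partial_x(-\partial_x^2u+u-u^2).
\end{equation}
Its nonconstant periodic traveling waves are $(u,v)=(U,V)(x-ct)$, where $V=-cU+b$ and
\begin{equation}\label{wave}
(U')^2=P(U),\qquad P(s)=-\tfrac23(s-e_1)(s-e_2)(s-e_3),\qquad e_1+e_2+e_3=\tfrac32(1-c^2).
\end{equation}
Here $e_1<e_2<e_3$, the profile oscillates between $e_2$ and $e_3$, and its minimal period is denoted by $T$. The speed $c$ may be any real number.

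Our starting point is the index theory of Bronski, Johnson and Kapitula \cite{BJK}. The linearization about the wave is a quadratic operator pencil, and they compute the sum $k_r+k_c+k_i^-$ of the numbers of real unstable eigenvalues, complex unstable eigenvalues, and imaginary eigenvalues of negative Krein signature. If the sum is zero, the wave is orbitally stable. For $T$-periodic perturbations they find that this happens above a critical speed. For $NT$-periodic perturbations, however, the sum is at least $2N-3$. On the line the energy has infinitely many negative directions. In these settings the index cannot prove stability.

We recall what else is known. The solitary waves of \eqref{gB} are orbitally stable for $1/4<c^2<1$ \cite{BS} and unstable for $c^2\le1/4$ \cite{Liu,LOWX}. Explicit solutions in which a solitary wave collapses are given in \cite{BZ}. Perturbations of periodic waves having the same period are treated in \cite{Arruda,HSS,BMR} as well as in \cite{BJK}. For some other integrable equations, subharmonic stability has been obtained by adding a higher conserved quantity to the energy \cite{DK,ND,GP}, an idea that goes back to \cite{MS}. For localized perturbations, the appropriate notion of stability allows the phase of the wave to vary in space \cite{JNRZ}. Linear results of this kind for equations of Korteweg--de Vries (KdV) type are in \cite{Rod,ARS}. Nonlinear results in Hamiltonian systems were long confined to plane waves, which become constant in polar coordinates \cite{Zh,BGR}. The first result beyond that class is the recent theorem of Bukieda and de Rijk \cite{BdR} on the cnoidal waves of KdV. For the periodic waves of \eqref{gB} we know of no earlier nonlinear stability result under subharmonic or localized perturbations. Unlike KdV, this equation has waves running in both directions, a Lax operator that is not self-adjoint, and solutions that blow up.

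Define the \emph{critical speed} $c_*>0$ by
\begin{equation}\label{cstar}
c_*^2=\min_{s<e_1}\frac{P'(s)^2}{12P(s)}.
\end{equation}
It depends only on the differences of the $e_j$, that is, on the shape of the profile. We prove the following alternative for every wave \eqref{wave}.
\begin{enumerate}
\item[(a)] If $c^2>c_*^2$, a perturbation of small size $\varepsilon$ in $H^1\times L^2$ produces a global solution. For all time this solution is within $C\varepsilon$ of $(U,V)(x-ct+\psi(t,x))$, for a phase satisfying $\|\partial_x\psi\|_{H^1}\le C\varepsilon$. The perturbation may be localized or $NT$-periodic, and the constants do not depend on $N$ (Theorem~\ref{t:stable}).
\item[(b)] If $c^2\le c_*^2$, there is a solution whose difference from the wave tends to zero in every $H^k(\R)$ as $t\to-\infty$, and which blows up in finite time (Theorem~\ref{t:blow}).
\end{enumerate}
The condition $c^2>c_*^2$ says exactly that the quartic $P'^2-12c^2P$ has four distinct real zeros. The proofs use integrability, and we make no claim for other nonlinearities.

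The proof of (a) uses the Miura map of \cite{FG,KW} (see also \cite{CL}). Miura maps were used to prove the stability of solitons in \cite{MV}. When $c^2>c_*^2$, this map sends the wave to a closed orbit of a planar vector field. The phase modulation is then just the angle along that orbit, as it is for a plane wave. The map also supplies a conserved quantity of lower order than the energy, and we show that a whole interval of combinations of the two has a nonnegative second variation. An interval of this kind appears in \cite{GP} for the Schr\"odinger equation. We find it by continuation to waves of zero amplitude, and we use the fact that it is an interval to deduce coercivity on the line. The proof of (b) uses a Darboux transformation at a branch point of the spectral curve, as in the construction of rogue waves on periodic backgrounds \cite{CP}.

In Section~\ref{s:2} we describe the wave in Miura variables. Sections~\ref{s:3} and~\ref{s:4} prove (a) and (b). In Section~\ref{s:5} we return to the instability index and examine the two limiting regimes of the wave family.

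\section{Preliminary result: the wave is a closed curve}\label{s:2}

\noindent\textbf{Notation:} The domain $\X$ is either $\R$ or $\R/NT\mathbb Z$ with $N\ge1$. We write $\|\cdot\|$ for the norm of $L^2(\X)$, and $\|(u,v)\|_E=\|u\|_{H^1(\X)}+\|v\|$. Constants may depend on the wave, but never on $\X$. We set $\partial=\partial_x$ and $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. A function is \emph{Floquet with multiplier $\vartheta$} if $f(x+T)=\vartheta f(x)$.

\medskip
The system \eqref{gB} is invariant under adding a constant to $v$, and under $(u,v)(t,x)\mapsto(u,-v)(t,-x)$. We may therefore assume that $c\ge0$, and choose $b$ as we please. The equation for a perturbation of the wave is semilinear in $H^1\times L^2$, so it is locally well-posed there. Its solution continues as long as $\|\cdot\|_E$ stays bounded.

\subsection{The Lax operator and the Miura map}

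In the variables $(n,m)=(1-2u,v)$, the system \eqref{gB} reads
\begin{equation}\label{nm}
n_t=-2m',\qquad m_t=\tfrac12(n'''-nn').
\end{equation}
It is the compatibility condition \cite{Zak} of
\begin{equation}\label{lax}
\cL f=\lambda f,\qquad f_t=\sqrt3f''+\frac{u}{\sqrt3}f,\qquad\text{where}\quad \cL=4\partial^3-n\partial-\frac{n'}2+\frac m{\sqrt3}.
\end{equation}
If $\cL f=\lambda f$ and $\cL^*g=\lambda g$, then
\[
[f,g]=4(f''g-f'g'+fg'')-nfg
\]
is independent of $x$. It is a nondegenerate pairing of the two solution spaces.

For $z=A+iB$, the Miura map is
\[
\cM(z)=\bigl(4A'+A^2+B^2,\ -2B''-3AB'-A'B-A^2B+\tfrac13B^3\bigr).
\]
Suppose that $f,g$ are real and nonvanishing on an interval, with $\cL f=\cL^*g=0$ and $[f,g]=0$. Then
\begin{equation}\label{zfg}
A=\frac{f'}f+\frac{g'}g,\quad B=\sqrt3\Bigl(\frac{f'}f-\frac{g'}g\Bigr)\qquad\Longrightarrow\qquad \cM(A+iB)=(n,m).
\end{equation}
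The first component is the equation $[f,g]/(fg)=0$, and the second is $\cL f/f+\cL^*g/g=0$.

Identify $\C$ with $\R^2$. The derivative of $\cM$ at $z$ is the operator
\[
D=\begin{pmatrix}4\partial+2A&2B\\ -B\partial-3B'-2AB&-2\partial^2-3A\partial-A'-A^2+B^2\end{pmatrix}.
\]
We need two classical identities, both of which can be checked by direct expansion. The first \cite{KW} is
\begin{equation}\label{KW}
D\partial D^*=\cJ(n,m),\qquad (n,m)=\cM(z),
\end{equation}
where
\[
\cJ(n,m)=\begin{pmatrix}-16\partial^3+4n\partial+2n'&6m\partial+4m'\\[2pt] 6m\partial+2m'&4\partial^5-5n\partial^3-\frac{15}2n'\partial^2+(n^2-\frac92n'')\partial+nn'-n'''\end{pmatrix}.
\]
For the second \cite{Adler}, associate with $y=(y_1,y_2)$ the operator
\[
\cB_y=2(y_1\partial-y_1')-2\sqrt3\bigl(y_2\partial^2-\tfrac12y_2'\partial+\tfrac16(y_2''-ny_2)\bigr),
\]
and set $(\dot n,\dot m)=\cJ(n,m)y$. Then
\begin{equation}\label{adler}
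\cL f=0\qquad\Longrightarrow\qquad \cL\cB_yf=\dot nf'+\tfrac12\dot n'f-\dot mf/\sqrt3.
\end{equation}

The modified Boussinesq equation is
\begin{equation}\label{mB}
z_t=\partial\bigl(-iz'+\tfrac i2\bar z^2\bigr).
\end{equation}
Its right side equals $-\frac12\partial D^*(0,1)^{\mathrm T}$. By \eqref{KW}, $\cM$ therefore maps solutions of \eqref{mB} to solutions of \eqref{nm}.

\subsection{The spectral curve of the wave}

From now on $\cL$ is evaluated at the wave. With $\beta=-c/(2\sqrt3)$ one has
\begin{equation}\label{conj}
e^{-\beta x}\cL e^{\beta x}=M+12\beta H+4\beta^3-\beta+b/\sqrt3,
\end{equation}
where
\[
H=\partial^2+U/3,\qquad M=4\partial^3+(2U-1+c^2)\partial+U'.
\]
For $s\in\C$ set $E(s)=(1-c^2)/4-s/6$. On the two-dimensional space $\ker(H-E(s))$, the profile equation gives
\begin{equation}\label{BC}
3M\chi=2(U-s)\chi'-U'\chi,\qquad 9M^2\chi=P(s)\chi .
\end{equation}
It also shows that $M$ maps this space into itself with trace zero. Hence for each point $p=(s,r)$ of the curve $r^2=P(s)$ there is a function $\chi_p$, unique up to a factor, with $H\chi_p=E(s)\chi_p$ and $3M\chi_p=r\chi_p$. By uniqueness $\chi_p$ is Floquet, and it can be taken real when $p$ is real. If $s\notin[e_2,e_3]$, then
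\begin{equation}\label{chi}
\frac{\chi_p'}{\chi_p}=\frac{U'+r}{2(U-s)},
\end{equation}
and we normalize by $\chi_p(0)=1$. Since $M^*=-M$, the functions $f_p=e^{\beta x}\chi_{(s,r)}$ and $g_p=e^{-\beta x}\chi_{(s,-r)}$ satisfy
\[
\cL f_p=\Lambda(p)f_p,\qquad \cL^*g_p=\Lambda(p)g_p,\qquad \Lambda(p)=\tfrac13(r+\sqrt3\,cs)+\Lambda_0 .
\]
The real constant $\Lambda_0$ can be adjusted through $b$.

The real part of the curve consists of an \emph{oval} over $[e_2,e_3]$ and an unbounded \emph{branch} over $(-\infty,e_1]$. On the branch, $f_p$ and $g_p$ are positive and have reciprocal multipliers. Distinct points of the branch have distinct multipliers. Indeed, if $(s,r)$ and $(\tilde s,\tilde r)$ have the same one, then the positive function $\chi_{(s,r)}\chi_{(\tilde s,-\tilde r)}$ is periodic. Green's formula gives $E(s)=E(\tilde s)$, so $s=\tilde s$, and then \eqref{chi} gives $r=\tilde r$.

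Let $I$ be the interior of the image of the oval under $\Lambda$. The function $\Lambda$ maps the branch onto $\R$. For $\lambda\in I$, the line $\Lambda=\lambda$ thus meets the curve at three real points with distinct values of $s$. The corresponding $f_p$ are linearly independent, because the values $E(s)$ are distinct.

It remains to locate the critical points of $\Lambda$, which are the solutions of
\[
P'(s)+2\sqrt3\,cr=0.
\]
For $c>0$ they correspond to the zeros of $\Delta=P'^2-12c^2P$, and the real zeros of $\Delta$ lie where $P>0$. There $(\sqrt P)''$ has the sign of $2PP''-P'^2$. The latter function has derivative $-8P$, is negative at $e_1$ and $e_2$, and tends to $+\infty$ as $s\to-\infty$. This has two consequences.
\begin{itemize}
\item On $(e_2,e_3)$ we have $(\sqrt P)''<0$, so for $c>0$ the quartic $\Delta$ has exactly two zeros there, both simple.
\item On $(-\infty,e_1)$ the function $(\sqrt P)'$ increases from $-\infty$ to a maximum at a single point $s_*$, and then decreases to $-\infty$. By \eqref{cstar}, the maximum value is $-\sqrt3\,c_*$.
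\end{itemize}
Set $p_*=(s_*,\sqrt{P(s_*)})$. If $c>c_*$, then $\Lambda$ has exactly two critical points on the branch, one on each side of $p_*$. If $0<c<c_*$, then $\Delta$ has a nonreal zero. If $c=0$, the zero of $P'$ in $(e_1,e_2)$ gives a critical point with $r$ imaginary. We have proved the following.

\begin{lemma}\label{l:curve}
For $\lambda\in I$, the space $\ker(\cL-\lambda)$ has a basis of Floquet solutions with real multipliers. Moreover:
\begin{enumerate}
\item[(i)] if $c>c_*$, the line $\Lambda=\Lambda(p_*)$ meets the branch at three distinct points, and so does not meet the oval;
\item[(ii)] if $c=c_*$, then $\mathrm d\Lambda/\mathrm ds=\mathrm d^2\Lambda/\mathrm ds^2=0$ at $p_*$;
\item[(iii)] if $0\le c<c_*$, then $\Lambda$ has a nonreal critical point.
\end{enumerate}
\end{lemma}

\subsection{The wave in Miura variables}

Suppose that $c>c_*$, and choose $b$ so that $\Lambda(p_*)=0$. Then $0\notin I$. The three points in Lemma~\ref{l:curve}(i) give positive solutions $f_1,f_2,f_3$ of $\cL f=0$, and positive solutions $g_1,g_2,g_3$ of $\cL^*g=0$. For $i\ne j$ the constant $[f_i,g_j]$ is Floquet with multiplier different from $1$, so it vanishes. Hence $[f_j,g_j]\neq0$.

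Let $Z=A+iB$ be given by \eqref{zfg} with $(f,g)=(f_1,g_3)$. It is $T$-periodic, and $\cM(Z)=(1-2U,V)$. Both $\rho_1=f_1'/f_1-\beta$ and $\rho_3=g_3'/g_3+\beta$ solve equations of the form $\rho'+\rho^2+U/3=\text{const}$. Furthermore,
\[
A=\rho_1+\rho_3,\qquad B+c=\sqrt3(\rho_1-\rho_3),\qquad 2U=1-4A'-A^2-B^2.
\]
The difference and the sum of the two Riccati equations show that $B'+A(B+c)$ and $A'-\frac12(A^2-B^2)-cB$ are constant. In other words,
\begin{equation}\label{planar}
Z'=X(Z),\qquad X(z)=\tfrac12\bar z^2-icz+\gamma,
\end{equation}
for some $\gamma\in\C$. The vector field $X$ is divergence free. Since $U$ has minimal period $T$, so does $Z$. Thus $Z$ parametrizes a smooth embedded closed curve, and $Z'\ne0$.

Now let $D$ be evaluated at $Z$. The equation $Dw=0$ is a periodic linear system for $(w_1,w_2,w_2')$. We obtain solutions by differentiating \eqref{zfg} at $\epsilon=0$ along the three families
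\[
(f_1+\epsilon f_2,\ g_3),\qquad (f_1,\ g_3+\epsilon g_2),\qquad \Bigl(f_1+\epsilon f_3,\ g_3-\epsilon\frac{[f_3,g_3]}{[f_1,g_1]}\,g_1\Bigr),
\]
each of which satisfies $[f,g]=0$. These solutions are linearly independent and Floquet, and their multipliers are positive and different from $1$. The system therefore has a Green's function bounded by $Ce^{-|x-y|/C}$. It follows that $D:H^2(\X)^2\to H^1(\X)\times L^2(\X)$ is invertible, with a bound independent of $\X$. The rest of $\cM(Z+w)-\cM(Z)$ is quadratic and cubic in $w$, so the contraction principle yields the following.

\begin{lemma}\label{l:miura}
Suppose that $c>c_*$. If $\varepsilon=\|(u_0-U,v_0-V)\|_E$ is sufficiently small, independently of $\X$, then there is $w_0$ with
\[
\cM(Z+w_0)=(1-2u_0,v_0),\qquad \|w_0\|_{H^2}\le C\varepsilon .
\]
If the perturbation belongs to $H^\infty$, so does $w_0$.
\end{lemma}

\begin{remark}\label{r:cont}
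The analysis of the branch only requires $e_1<e_2\le e_3$. By \eqref{chi}, the function $Z$ and its derivatives depend continuously on the parameters in the region $c>c_*$, up to and including $e_2=e_3$.
\end{remark}

\section{Main result: the nonlinear stability theorem}\label{s:3}

Throughout this section $c>c_*$. Until the statement of the theorem we work in the frame moving with speed $c$.

\subsection{A family of conserved functionals}

Write $(u,v)=(U+\tilde u,V+\tilde v)$ and $z=Z+w$, and set
\begin{align*}
\cH&=\int_\X\Bigl(\tfrac12\tilde u'^2+\tfrac12(1-2U)\tilde u^2-\tfrac13\tilde u^3+\tfrac12\tilde v^2+c\tilde u\tilde v\Bigr)\dd x,\\
\cK&=\int_\X\Bigl(\Im(\bar ww')+\Im(Zw^2)+c|w|^2+\tfrac13\Im w^3\Bigr)\dd x .
\end{align*}
In the moving frame, \eqref{nm} and \eqref{mB} become
\begin{equation}\label{flows}
(n,m)_t=-2\sigma\partial\,\nabla_{n,m}\cH,\qquad z_t=\tfrac12\partial\,\nabla\cK=-i\partial\bigl(z'-X(z)\bigr).
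\end{equation}
With $(1-2u,v)=\cM(z)$, the functional
\[
\cF_\alpha[w]=\cH+\alpha\cK
\]
is therefore conserved by $H^\infty$ solutions, for every $\alpha\in\R$. Its quadratic part is $Q_\alpha(w)=\frac12\langle\bH_\alpha w,w\rangle$, where
\[
\bH_\alpha=D^*\bL D+\alpha\bK,\qquad \bL=\begin{pmatrix}\frac14(-\partial^2+n)&-c/2\\-c/2&1\end{pmatrix},\qquad \bK w=-2i\bigl(w'-X'(Z)w\bigr).
\]
Here and in the next subsection $(n,m)=(1-2U,V)$. The operator $\bH_\alpha$ is self-adjoint, has periodic coefficients, and has leading part $4\partial^4$.

The map $\cM$ intertwines the two vector fields in \eqref{flows}. Linearizing this fact at $Z$ gives $D\partial\bK=-4\sigma\partial\bL D$. For constant $\mu$ we also have $\cJ(n,m+\mu)=\cJ(n,m)+6\mu\sigma\partial$. Together with \eqref{KW}, these give the key identity
\begin{equation}\label{key}
D\partial\,\bH_\alpha=\cJ(n,m-\sqrt3\lambda)\,\bL D,\qquad \alpha=\tfrac{3\sqrt3}2\lambda .
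\end{equation}
Replacing $m$ by $m-\sqrt3\lambda$ replaces $\cL$ by $\cL-\lambda$.

\subsection{Nonnegativity of the second variation}

Fix $\lambda\in I$, and let $\alpha$ be as in \eqref{key}, so that $\alpha\ne0$. We regard $\bH_\alpha$ as a real $2\times2$ system and complexify it. Fix a nonreal $\varrho$ with $|\varrho|=1$, and consider $\bH_\alpha$ acting on Floquet functions with multiplier $\varrho$. This operator has compact resolvent and is bounded below.

We first show that its kernel is trivial. If $\bH_\alpha w=0$, then by \eqref{key} the function $y=\bL Dw$ solves $\cJ(n,m-\sqrt3\lambda)y=0$. By \eqref{adler}, $\cB_y$ maps $\ker(\cL-\lambda)$ into itself. The coefficients of $\cB_y$ have multiplier $\varrho$, so it sends a solution with multiplier $\vartheta$ to one with multiplier $\varrho\vartheta$. By Lemma~\ref{l:curve}, $\ker(\cL-\lambda)$ is spanned by Floquet solutions and all of its multipliers are real. Hence $\cB_y$ annihilates this three-dimensional space. As $\cB_y$ has order at most two, it follows that $y=0$.

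We now have $\bK w=0$, so $w$ solves the linearization of \eqref{planar}. That system has trace zero and has the periodic solution $Z'$. Both of its multipliers equal $1$, and so $w=0$.

Next we deform the wave. First increase $c$, keeping the differences of the $e_j$ fixed. Then let $e_3-e_2$ tend to zero, keeping $c$ and $e_2-e_1$ fixed. The speed $c_*$ is bounded during the second stage, as one sees by taking $s=e_1-1$ in \eqref{cstar}. We can therefore arrange that $c>c_*$ along the whole path, including its endpoint. Keep $\lambda$ at a fixed relative position in the interval $I$. By Remark~\ref{r:cont}, the lowest eigenvalue of $\bH_\alpha$ varies continuously, and we have just seen that it does not vanish before the endpoint. It suffices to show that it is positive there.

At the endpoint, $U\equiv e_2$ and all coefficients are constant. We have
\[
n=|Z|^2\ge0,\qquad T=2\pi/\kappa,\qquad \kappa^2=-\tfrac12P''(e_2)=c^2-n>0 .
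\]
The interval $I$ has shrunk to the point $\lambda=\Lambda(e_2,0)$. By \eqref{conj} and \eqref{BC}, the functions $e^{(\beta\pm i\kappa/2)x}$ lie in $\ker(\cL-\lambda)$. The three exponents sum to zero, so the third is $-2\beta=c/\sqrt3$. With $m_\lambda=m-\sqrt3\lambda$ and $\Pi(\omega)=4\omega^3-3n\omega$, this says that
\[
3m_\lambda=-\Pi(c).
\]
Let $\omega=(\xi^2+n)^{1/2}$. The symbol of $D$ is invertible for all but finitely many $\xi$. For such $\xi\neq0$, \eqref{key} shows that the Hermitian symbol of $\bH_\alpha$ is similar to
\[
\begin{pmatrix}4(4\xi^2+n)&6m_\lambda\\6m_\lambda&(4\xi^2+n)\omega^2\end{pmatrix}
\begin{pmatrix}\omega^2/4&-c/2\\-c/2&1\end{pmatrix}.
\]
Its eigenvalues are therefore
\[
(\omega-c)\bigl(\Pi(\omega)-\Pi(c)\bigr)\qquad\text{and}\qquad(\omega+c)\bigl(\Pi(\omega)+\Pi(c)\bigr),
\]
and by continuity this holds for all $\xi$. The function $\Pi$ is nonnegative and strictly increasing on $[\sqrt n,\infty)$, which contains both $\omega$ and $c$. Both eigenvalues are thus positive unless $\omega=c$, that is, unless $\xi=\pm\kappa$. These two frequencies have multiplier $1\neq\varrho$, so the lowest eigenvalue at the endpoint is positive.

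We conclude that $\bH_\alpha$ is positive for every nonreal $\varr\,$-independent choice of unit multiplier, that is, for all $|\varrho|=1$ with $\varrho\ne\pm1$. The Bloch decomposition now gives the following.

\begin{lemma}\label{l:nonneg}
For every $\alpha$ in the nonempty open interval $\frac{3\sqrt3}2I$, one has $Q_\alpha\ge0$ on $H^2(\R)$.
\end{lemma}

\subsection{Coercivity modulo the phase}

Fix such an $\alpha$, and drop it from the notation. Let $Y=iZ'/|Z'|^2$, so that $\Im(\overline{Z'}Y)=1$. The map $(\varphi,\eta)\mapsto Z(\varphi)+\eta Y(\varphi)$ defines coordinates in a tubular neighborhood of the closed curve. We consider functions of the form
\begin{equation}\label{polar}
z=Z(\varphi)+\eta Y(\varphi),\qquad \varphi=x+\psi,\qquad \psi,\eta\in H^2(\X),
\end{equation}
and set
\[
\zeta=(\eta,\eta',\eta'',\psi',\psi'').
\]
The vector $\zeta$ does not contain $\psi$ itself, which may be large. Our first task is to write $\cF$ in terms of $\zeta$.

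For compactly supported or periodic $w$ we have $\cF[w]=\int(\mathfrak e(z)-\mathfrak e(Z))\dd x$, where
\[
\mathfrak e=\tfrac12u'^2+\tfrac12u^2-\tfrac13u^3+\tfrac12v^2+cuv+a_1u+a_2v+\alpha\Bigl(\Im(\bar zz')+\tfrac13\Im z^3+c|z|^2+2\Im(\bar\gamma z)\Bigr).
\]
Here $(1-2u,v)=\cM(z)$, and the constants $a_1,a_2$ are chosen to make $Z$ an extremal. The density $\mathfrak e$ is a polynomial in $(z,z',z'')$ and their conjugates, with constant coefficients. It has degree two in $z''$, with leading part $2|z''|^2$. In the coordinates \eqref{polar},
\[
\mathfrak e=h_0+h_1\eta+h_2\eta'+h_3\eta''+h_4\psi'+h_5\psi''+O(|\zeta|^2),
\]
where the $h_j$ are $T$-periodic functions of $\varphi$.

We work modulo terms of order $|\zeta|^2$, and modulo $x$-derivatives of smooth functions of $(\varphi,\eta,\eta',\psi')$ that are periodic in $\varphi$. Since $\varphi'=1+\psi'$, we have
\[
h_2\eta'\equiv-h_2'\eta,\qquad h_3\eta''\equiv h_3''\eta,\qquad h_5\psi''\equiv-h_5'\psi',\qquad h_0\equiv\bar h_0+(\bar h_0-h_0)\psi',
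\]
where $\bar h_0$ is the mean of $h_0$. Thus $\mathfrak e\equiv\bar h_0+h_6(\varphi)\eta+h_7(\varphi)\psi'$. Because $Z$ is an extremal, $h_6=0$ and $h_7$ is constant. It follows that
\begin{equation}\label{local}
\cF[w]=\int_\X\mathfrak q(\varphi;\zeta)\dd x,
\end{equation}
where $\mathfrak q$ vanishes to second order at $\zeta=0$ and has degree two in $(\eta'',\psi'')$. On $\R$, we first obtain \eqref{local} for compactly supported $(\psi,\eta)$ and then extend it by density.

Let $\mathfrak q_2$ be the part of $\mathfrak q$ that is quadratic in $\zeta$. When $(\eta,\eta',\psi')$ is small,
\begin{equation}\label{cubic}
|\mathfrak q-\mathfrak q_2|\le C|(\eta,\eta',\psi')|\,|\zeta|^2 .
\end{equation}
Expanding \eqref{local} to second order gives
\begin{equation}\label{Qlocal}
Q(\psi Z'+\eta Y)=\int_\X\mathfrak q_2(x;\zeta)\dd x .
\end{equation}
In particular $Q\le C\|\zeta\|^2$. The part of $\mathfrak q_2$ that is quadratic in the second derivatives is $2|\psi''Z'+\eta''Y|^2$, so
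\begin{equation}\label{garding}
\|\eta''\|^2+\|\psi''\|^2\le C\,Q+C\bigl(\|\eta\|_{H^1}^2+\|\psi'\|^2\bigr).
\end{equation}

We now remove the lower-order terms in \eqref{garding}, first for $\X=\R$. Let $K$ be the quadratic part of $\cK$, and use the same letter for its polarization. Since $X$ is divergence free, $Y'-X'(Z)Y=d\,Z'$ for a real periodic function $d$. For $w=\psi Z'+\eta Y$ this gives
\[
K(w)=\int\Im\bigl(\bar w\,(w'-X'(Z)w)\bigr)\dd x=-\int(2\eta\psi'+d\,\eta^2)\dd x .
\]
Lemma~\ref{l:nonneg} holds on an open interval, so $Q\pm\delta K\ge0$ for some $\delta>0$. Polarization gives, for $\tilde w=\tilde\psi Z'+\tilde\eta Y$,
\[
\Bigl|\int\bigl(\eta\tilde\psi'+\tilde\eta(\psi'+d\,\eta)\bigr)\dd x\Bigr|\le\delta^{-1}Q(w)^{1/2}Q(\tilde w)^{1/2}\le C\,Q(w)^{1/2}\bigl(\|\tilde\psi'\|_{H^1}+\|\tilde\eta\|_{H^2}\bigr).
\]
Derivatives of $H^2(\R)$ functions are dense in $H^1(\R)$. Taking $\tilde\eta=0$, and then $\tilde\psi=0$, we obtain
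\[
\|\eta\|_{H^{-1}}+\|\psi'\|_{H^{-2}}\le C\,Q(w)^{1/2}.
\]
Interpolating with \eqref{garding} yields
\begin{equation}\label{coerc}
\int_\X\mathfrak q_2(x;\zeta)\dd x\ge C^{-1}\|\zeta\|^2
\end{equation}
for $\X=\R$. If $\psi$ and $\eta$ are $NT$-periodic, multiply them by a smooth cutoff at scale $R$, apply the inequality on $\R$, divide by $R$, and let $R\to\infty$. This proves \eqref{coerc} on every circle, with the same constant.

Finally, suppose that $\|\zeta\|$ is small. Then $\|(\eta,\eta',\psi')\|_\infty\le C\|\zeta\|$, and $y=\varphi(x)$ is a diffeomorphism of $\X$. Define $\hat\psi(y)=\psi(x)$ and $\hat\eta(y)=\eta(x)$, and let $\hat\zeta$ be the corresponding vector of $y$-derivatives. By the chain rule,
\[
|\hat\zeta(y)-\zeta(x)|\le C\|\zeta\|\,|\zeta(x)|,\qquad \mathrm dy=(1+O(\|\zeta\|))\dd x .
\]
Hence \eqref{local} and \eqref{cubic} give
\[
\cF[w]=\int_\X\mathfrak q_2(y;\hat\zeta)\dd y+O(\|\zeta\|^3).
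\]
Applying \eqref{coerc} to $(\hat\psi,\hat\eta)$, we arrive at the nonlinear estimate.

\begin{lemma}\label{l:coerc}
There are $\delta_0,C>0$, independent of $\X$, such that every function \eqref{polar} with $\|\zeta\|\le\delta_0$ satisfies
\[
C^{-1}\|\zeta\|^2\le\cF[z-Z]\le C\|\zeta\|^2 .
\]
\end{lemma}

\subsection{The evolution}

Consider first a perturbation in $H^\infty$ with small energy norm $\varepsilon$, and let $w_0$ be given by Lemma~\ref{l:miura}. The equation for $w$ is
\[
w_t=-iw''+cw'+i\bar z\,\bar w'+i\overline{Z'}\,\bar w .
\]
Its second-order part is skew-adjoint with constant coefficients, and its first-order part is a real symmetric system. The energy method \cite{Kato} therefore provides an $H^\infty$ solution, which continues as long as $\|w\|_{W^{1,\infty}}$ is bounded. The image $\cM(z)$ is the solution of \eqref{gB} with the given data.

Initially $z$ has the form \eqref{polar}, with $\|\psi\|_{H^2}+\|\eta\|_{H^2}\le C\varepsilon$. As long as $z$ remains in the tubular neighborhood, we continue $\varphi$ continuously in time. Then $\psi$ and $\eta$ remain in $H^2(\X)$ and depend continuously on $t$. While $\|\zeta(t)\|\le\delta_0$, Lemma~\ref{l:coerc} and the conservation of $\cF$ give
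\[
\|\zeta(t)\|^2\le C\cF[w_0]\le C\varepsilon^2 .
\]
For small $\varepsilon$ this keeps $\|\zeta\|$ below $\delta_0$, keeps $z$ inside the neighborhood, and bounds $\|w\|_{W^{1,\infty}}$. So the solution is global, and $\|\zeta(t)\|\le C\varepsilon$ for all $t\in\R$.

The functions $u-U\circ\varphi$, $(u-U\circ\varphi)'$, $v-V\circ\varphi$ and $\partial(z'-X(z))$ all vanish when $\zeta=0$. Each is bounded pointwise by $C|\zeta|$. The first three bounds give the modulated estimate in the energy norm. By \eqref{flows}, the last gives $\|\psi_t\|\le C\varepsilon$. Consequently
\begin{equation}\label{lin}
\|\psi(t)\|+\|(u(t)-U,v(t)-V)\|_E\le C\varepsilon(1+|t|).
\end{equation}

A general perturbation in $H^1\times L^2$ is a limit of perturbations in $H^\infty$. By continuous dependence, the bound on $(u,v)$ in \eqref{lin} passes to the limit on the interval of existence, which is therefore $\R$. For fixed $t$ the phases are bounded in $H^2$, so a subsequence converges weakly and locally in $C^1$. The remaining estimates pass to the limit by lower semicontinuity. Returning to the original frame, we have proved the first main result.

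\begin{theorem}\label{t:stable}
Let $(U,V)$ be a wave \eqref{wave} with $c^2>c_*^2$. There are $\varepsilon_0,C>0$, depending only on the wave, with the following property. Let $\X=\R$, or let $\X=\R/NT\mathbb Z$ for any $N\ge1$, and suppose that
\[
\varepsilon=\|(u_0-U,v_0-V)\|_{H^1(\X)\times L^2(\X)}\le\varepsilon_0 .
\]
Then the solution of \eqref{gB} with data $(u_0,v_0)$ exists for all $t\in\R$. For each $t$ there is $\psi\in H^2(\X)$ such that, with $\varphi(x)=x-ct+\psi(x)$,
\[
\|u(t)-U\circ\varphi\|_{H^1(\X)}+\|v(t)-V\circ\varphi\|_{L^2(\X)}+\|\psi'\|_{H^1(\X)}\le C\varepsilon
\]
and $\|\psi\|_{L^2(\X)}\le C\varepsilon(1+|t|)$.
\end{theorem}

\begin{remark}
The perturbation need not have zero mean, preserve the momentum, or have any symmetry. No nondegeneracy hypothesis is made on the wave beyond $c^2>c_*^2$.
\end{remark}

\begin{remark}
On a circle, $\cK$ is an affine combination of $\int u$, $\int v$ and $\int z$. By \eqref{zfg}, the last of these records two Floquet exponents of the Lax operator. The correction to the energy is thus nonlocal in $(u,v)$ and of lower order. This is why the theorem holds in the energy space.
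\end{remark}

\section{Main result, continued: blow-up at and below the critical speed}\label{s:4}

We now suppose that $0\le c\le c_*$. We work in the original frame and set $\xi=x-ct$.

We use the Darboux--Crum theorem \cite{MSa} in the following form. Let $(u,v)$ be a real-analytic solution of \eqref{gB}. Let $\phi_1,\dots,\phi_j$ be complex solutions of both equations in \eqref{lax}, each with its own value of $\lambda$, and let $W$ be their Wronskian in $x$. Wherever $W\ne0$, the pair
\begin{equation}\label{darboux}
\bigl(u+6\,\partial_x^2\log W,\ v+6\,\partial_x\partial_t\log W\bigr)
\end{equation}
solves \eqref{gB}. Moreover, the map $\phi\mapsto W(\phi_1,\dots,\phi_j,\phi)/W$ takes solutions of \eqref{lax} to solutions of \eqref{lax} for the new pair, with the same $\lambda$.

For $s\notin[e_2,e_3]$, the function
\[
F_p(t,x)=\exp\bigl(\beta\xi+\sqrt3\,(E(s)-\beta^2)t\bigr)\,\chi_p(\xi)
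\]
solves \eqref{lax} with $\lambda=\Lambda(p)$. Where $r\ne0$ it is holomorphic in $s$. Let $k(s)$ be the mean of $\rho=\chi_p'/\chi_p$, and set
\begin{equation}\label{theta}
\theta=\partial_s\log F_p=k'(s)\,\xi-\frac t{2\sqrt3}+(\text{a periodic function of }\xi).
\end{equation}
By the normalization of $\chi_p$, both $\theta$ and $\partial_s\theta$ vanish at $(t,x)=(0,0)$.

To compute $k'$, differentiate $\rho'+\rho^2=E(s)-U/3$ in $s$ and use \eqref{chi}. This gives
\[
\bigl((U-s)\partial_s\rho\bigr)'+r\,\partial_s\rho=-(U-s)/6 .
\]
If $\overline U\in(e_2,e_3)$ denotes the mean of $U$, averaging yields
\[
k'(s)=\frac{s-\overline U}{6r}.
\]
For any $\mu>0$, the cubic $P(s)-\mu(s-\overline U)^2$ is positive at $-\infty$ and at $\overline U$, and negative at $e_1$, $e_2$ and $e_3$. It therefore has three simple real zeros, and $P>0$ at each of them. Taking $\mu=1/(36k'^2)$, we conclude that
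\begin{equation}\label{kfacts}
\begin{aligned}
&k'\notin\R&&\text{at every nonreal point of the curve},\\
&k'\ne0\ \text{ and }\ k''\ne0&&\text{at every point of the branch with }r\ne0 .
\end{aligned}
\end{equation}

\subsection{Subcritical speeds}

Let $c<c_*$, and let $p=(s,r)$ be a nonreal critical point of $\Lambda$. Then $r\ne0$ and $s\notin[e_2,e_3]$. Since $\mathrm d\Lambda/\mathrm ds=0$, the function $\phi=\partial_sF_p=\theta F_p$ solves \eqref{lax}, and so does its conjugate.

The periodic function $\Im\rho$ has no zeros. If $s$ is real, then $r$ is imaginary, and this is clear from \eqref{chi}. If $s$ is not real, then $|\chi_p|^2\Im\rho$ has derivative $|\chi_p|^2\Im E(s)$. It is then both strictly monotone and Floquet, and so cannot vanish.

Consequently $W_0=W(F_p,\overline{F_p})=-2i|F_p|^2\Im\rho$ has no zeros, and
\[
W(\phi,\bar\phi)=W_0\,\tau,\qquad \tau=|\theta|^2+\frac{\Im(\bar\theta\,\theta_x)}{\Im\rho}.
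\]
Here $\tau=|\theta|^2+O(|\theta|)$. By \eqref{theta} and \eqref{kfacts}, we have $|\theta|\ge C^{-1}(|\xi|+|t|)-C$.

\subsection{The critical speed}

Let $c=c_*$ and $p=p_*$. By Lemma~\ref{l:curve}(ii), the function $\phi=\partial_s^2F_p$ solves \eqref{lax}. With $W_0=F_p>0$ we have $\phi=W_0\tau$, where
\[
\tau=\theta^2+\partial_s\theta=\theta^2+\frac{k''}{k'}\Bigl(\theta+\frac t{2\sqrt3}\Bigr)+O(1).
\]
By \eqref{kfacts}, $k''/k'$ is real and nonzero. Hence $\tau\ge C^{-1}(\theta^2+|t|)$ for all large $|t|$ of one sign. The symmetry $(t,x)\mapsto(-t,-x)$ of \eqref{gB} maps the wave to a translate of itself. We may therefore assume that this sign is negative.

\subsection{The solution}

In both cases we apply \eqref{darboux} with $W=W_0\tau$. The result is
\begin{equation}\label{sol}
(u,v)=(U_1,V_1)(\xi)+6\,(\partial_x^2,\ \partial_x\partial_t)\log\tau ,
\end{equation}
where $(U_1,V_1)$ is the Darboux transform of the wave by $W_0$.

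We first identify $(U_1,V_1)$. The function $W_0$ is an exponential in $t$ times a nonvanishing Floquet function of $\xi$, and it has constant argument. So $(U_1,V_1)$ is a real periodic traveling wave with speed $c$, and $V_1=-cU_1+b$. Let $P_1$ be the cubic with $(U_1')^2=P_1(U_1)$ and $2U_1''=P_1'(U_1)$ whose two leading coefficients are those of $P$. The transformation preserves both the time exponent and the eigenvalue of each $F_q$, and it annihilates at most two of these functions. Applying \eqref{conj} and \eqref{BC} to the new wave, we find that $P_1(s)=P(s)$ for infinitely many $s$. Thus $P_1=P$. Since $P$ has simple zeros, $U_1$ is not constant, and hence it is a translate of $U$.

In both cases the function $\tau$ is real-analytic and has the following properties.
\begin{enumerate}
\item[(1)] $\tau(0,0)=0$.
\item[(2)] $\tau\ge C^{-1}(|\theta|^2+|t|)$ for all sufficiently negative $t$.
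\item[(3)] On bounded time intervals, $\tau\ge C^{-1}x^2$ for large $|x|$.
\item[(4)] Every derivative of $\tau$ of positive order is $O(1+|\theta|)$.
\end{enumerate}
By (1)--(3) there is a first time $T_*\le0$ at which $\tau$ vanishes, say at $x=x_*$. By (3) and (4), the last term in \eqref{sol} belongs to $H^\infty(\R)$ for $t<T_*$. By (2) and (4), for very negative $t$ the square of each of its Sobolev norms is at most
\[
C\int_\R\frac{\mathrm dx}{|\theta|^2+|t|}\le C|t|^{-1/2}.
\]

Finally, suppose that $\|\partial_x^2\log\tau(t_j)\|_\infty$ were bounded along a sequence $t_j\uparrow T_*$. Integrating twice from a point where $\tau(T_*,\cdot)>0$, we would find that $\log\tau(t_j,x_*)$ is bounded. This contradicts $\tau(T_*,x_*)=0$. After a translation in $x$, we have proved the second main result.

\begin{theorem}\label{t:blow}
Let $(U,V)$ be a wave \eqref{wave} with $c^2\le c_*^2$. Then \eqref{gB} has a smooth real solution on an interval $(-\infty,T_*)$, with $T_*<\infty$, such that $(u,v)(t)-(U,V)(\cdot-ct)\in H^\infty(\R)$ and
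\[
\lim_{t\to-\infty}\|(u,v)(t)-(U,V)(\cdot-ct)\|_{H^k(\R)}=0\quad\text{for every }k,\qquad \lim_{t\uparrow T_*}\|u(t)\|_{L^\infty}=\infty .
\]
In particular, arbitrarily small localized perturbations of the wave blow up in finite time.
\end{theorem}

\begin{remark}
Theorems~\ref{t:stable} and~\ref{t:blow} together cover every periodic traveling wave, including those at the threshold. They do not decide the stability of a wave with $c^2\le c_*^2$ on one fixed circle. As we will see, such a wave can be stable when $N=1$.
\end{remark}

\section{Applications: comparison with the instability index}\label{s:5}

\subsection{Example: stable waves of arbitrarily large index}

On $\R/NT\mathbb Z$, the Poincar\'e inequality bounds the difference between $\psi$ and its mean by $CN\|\psi'\|$. Theorem~\ref{t:stable} therefore contains orbital stability in the usual sense.

\begin{corollary}
If $c^2>c_*^2$, then for every $N\ge1$ and every $NT$-periodic perturbation of size $\varepsilon\le\varepsilon_0$,
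\[
\sup_{t\in\R}\ \inf_{x_0\in\R}\|(u,v)(t)-(U,V)(\cdot+x_0)\|_E\le CN\varepsilon ,
\]
where $\varepsilon_0$ and $C$ do not depend on $N$.
\end{corollary}

The index of \cite[Section~4.2]{BJK}, whenever it is defined, equals the number of negative eigenvalues of $-\partial^2+1-c^2-2U$ minus at most two. The kernel element $U'$ has $2N$ zeros on this circle, so that operator has at least $2N-1$ negative eigenvalues. The index is thus at least $2N-3$. On the other hand, linearizing \eqref{lin} excludes exponential growth. For $c^2>c_*^2$ we conclude that
\[
k_r=k_c=0,\qquad k_i^-\ge2N-3 .
\]
These waves are nonlinearly stable however many eigenvalues of negative Krein signature they carry.

\subsection{Case study: the long-wave and small-amplitude limits}

Set $\ell=e_2-e_1$ and $h=e_3-e_1$. With $y=e_1-s$, formula \eqref{cstar} becomes
\[
c_*^2=\frac1{18}\,\min_{y>0}\ y(y+\ell)(y+h)\Bigl(\frac1y+\frac1{y+\ell}+\frac1{y+h}\Bigr)^2 .
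\]
The function being minimized is increasing in $\ell$. It equals $(3y+2h)^2/(y+h)$ when $\ell=0$, and $(3y+h)^2/y$ when $\ell=h$. Hence $c_*^2$ increases from $2h/9$ in the solitary wave limit $\ell\to0$ to $2h/3$ in the small-amplitude limit $\ell\to h$.

Consider the family $U''=(1-c^2)U-U^2$, with $|c|<1$, studied in \cite[Section~4.2.2]{BJK}. In both limits $h\to\frac32(1-c^2)$.

Waves sufficiently close to the solitary wave are therefore stable if $c^2>1/4$, and have perturbations that blow up if $c^2<1/4$. This is the threshold found for the solitary wave itself in \cite{BS,Liu}.

Waves of sufficiently small amplitude are stable if $c^2>1/2$, and have perturbations that blow up if $c^2<1/2$. For $T$-periodic perturbations, by contrast, the threshold speed found in \cite{BJK} tends to zero with the amplitude. For $0<c^2<1/2$ there are thus waves with index zero, orbitally stable on their own period, that are destroyed in finite time by arbitrarily small localized perturbations.

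\end{document}
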